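\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}
\title{\bf Large data decay, scattering and blow-up\\ for a class of dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}\quad We find substitutes for the pseudo-conformal and variance identities for $i\partial_tu=\phi(D)u\pm|u|^\kappa u$ on $\R^n$, where $\phi$ is convex but need not be radial or homogeneous. In the defocusing case, localized data of any size give solutions which scatter in the energy space for every $\kappa>2/n$, and this exponent cannot be lowered. In the focusing case, localized solutions of negative energy blow up in finite time, without any symmetry, when $\kappa$ exceeds an explicit threshold. For the fourth order Schr\"odinger equation this threshold is at most $28/(3n)$.

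{\bf Keywords:}\quad Decay estimates, scattering, blow-up, Legendre transform

{\bf MS Classification:}\quad 35Q55, 35B40, 35B44

\section{Introduction}

This paper is concerned with large solutions of
\begin{equation}\label{eq}
i\partial_tu=\phi(D)u\pm|u|^\kappa u,\qquad u(0)=u_0,
\end{equation}
where $x\in\R^n$, $n\ge1$, $D=-i\nabla$ and $\kappa>0$. The sign $+$ is the defocusing one. Examples are the fourth order Schr\"odinger equation ($\phi=|\xi|^4$ or $|\xi|^4+|\xi|^2$) and the fractional Schr\"odinger equation ($\phi=|\xi|^m$).

Guo, Peng and Wang \cite{GPW} gave a unified proof of the linear decay estimates for radial, non-homogeneous $\phi$, and applied them to small data problems above powers of Strauss type. Linear estimates alone do not describe large solutions. For $\phi=|\xi|^2$ this is done by two exact identities. The pseudo-conformal law of Ginibre and Velo \cite{GV} gives decay in the defocusing case. From it Tsutsumi and Yajima \cite{TY} obtained scattering in $L^2$ for all $\kappa>2/n$, and Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV} obtained it in $H^1$. Scattering fails for $\kappa\le2/n$ \cite{St,Ba}. The variance identity gives Glassey's blow-up theorem \cite{Gl} in the focusing case.

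Both identities are special to $|\xi|^2$, and much less is known for other symbols. For the fourth order equation, large data scattering has been proved only for powers $\kappa\ge8/n$ (see \cite{Pa,PS,PX}); for small localized data and $\kappa>4/n$ see \cite{HMN}. For the fractional equation the large data results, such as \cite{GSWZ}, assume radial symmetry. The virial blow-up theorems of Boulenger and Lenzmann \cite{BL} and of Boulenger, Himmelsbach and Lenzmann \cite{BHL} concern radial solutions in dimensions $n\ge2$; see \cite{Gou} for cylindrical symmetry. For these equations we know of no large data scattering theorem below the mass-critical power, and of no analogue of Glassey's theorem without symmetry.

We prove both, for a whole class of symbols. Assume that $\phi$ is continuous, $\phi(0)=0$, that $\phi$ is smooth and positive away from the origin, and that for $\xi\ne0$:

(H1) $\phi(-\xi)\lesssim\phi(\xi)$, and $|\partial^\alpha\phi(\xi)|\le C_\alpha|\xi|^{-|\alpha|}\phi(\xi)$ for all $\alpha$.

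(H2) $\nabla^2\phi(\xi)\gtrsim|\xi|^{-2}\phi(\xi)I$.

(H3) There is $m>1$ with $m'<n+2m$ such that $\phi(s\xi)\gtrsim s^m\phi(\xi)$ for $s\ge1$.

\noindent Here $m'=m/(m-1)$. The following condition is used only for uniqueness.

(H4) $\phi(\xi)\gtrsim|\xi|^{m_1}$ for $|\xi|\ge1$, where either $m_1>n$, or $m_1\ge2$ and $(n-m_1)\kappa<2m_1$.

\begin{remark}\rm
The class (H1)--(H3) is closed under sums and invertible linear changes of variables. It contains every radial symbol with $\phi',\phi''>0$ which satisfies the four hypotheses of \cite{GPW} with $\alpha_j=m_j\ge 3/2$, after subtracting a constant.
\end{remark}

Let $g(x)=\sup_\xi(x\cdot\xi-\phi(\xi))$ be the Legendre transform of $\phi$. Put
\[
q=\kappa+2,\quad a=\frac{n\kappa}2,\quad P(u)=\frac2q\|u\|_q^q,\quad E(u)=(\phi(D)u,u)\pm P(u).
\]
The energy space $\cH$ has norm $\|(1+\phi(D))^{1/2}u\|_2$, and
\[
\Sigma=\Big\{u\in\cH\cap L^q:\ \int g(x)|u|^2dx<\infty\Big\}.
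\]
A \emph{weak solution} is bounded and weakly continuous in $\cH\cap L^q$ and satisfies \eqref{eq} in $\cH^*+L^{q'}$. A \emph{strong solution} has $u$, $\phi(D)u$ and $\partial_tu$ continuous in $L^2$. Our main results are as follows.

\begin{theorem}\label{t1}
Assume (H1)--(H3), take the sign $+$, and let $u_0\in\Sigma$. Then \eqref{eq} has a weak solution on $[0,\infty)$ with the properties below. Under (H4) it is the only weak solution.\\
(a) For $t\ge2$,
\[
\|u(t)\|_{\kappa+2}^{\kappa+2}\lesssim\begin{cases}t^{-n\kappa/2},&\kappa<2/n,\\ t^{-1}\log t,&\kappa=2/n,\\ t^{-1},&\kappa>2/n.\end{cases}
\]
(b) If $\kappa>2/n$, there is $u_+\in\cH$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u(t)-e^{-it\phi(D)}u_+\|_{\cH}=0 .
\end{equation}
(c) Let $\kappa<2/n$, or $\kappa=2/n$ and $n\ge2$. If $u_0\ne0$, then $e^{it\phi(D)}u(t)$ has no limit in $L^2$.
\end{theorem}

\begin{theorem}\label{t2}
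Assume (H1)--(H4), $n\ge3$, $\kappa>2/n$, and take the sign $+$. Then \eqref{scat} holds for all $u_0$ in a dense $G_\delta$ subset of $\cH$.
\end{theorem}

For the focusing equation, put $\tilde\phi=\xi\cdot\nabla\phi-\phi$. Let $a_*(\phi)$ be the infimum of the numbers $a_1$ for which there is $\gamma>0$ such that, for all $\xi,\eta$,
\begin{equation}\label{astar}
\eta\cdot\nabla\phi(\xi)-\xi\cdot\nabla\phi(\eta)\le\gamma\tilde\phi(\eta)+\gamma^{-1}\big(a_1\phi(\xi)-\xi\cdot\nabla\phi(\xi)\big).
\end{equation}
This number is finite, by \eqref{leg} and \eqref{young} below.

\begin{theorem}\label{t3}
Assume (H1)--(H3), take the sign $-$, and let $\kappa>2a_*(\phi)/n$. If $u_0\in\Sigma$ and $E(u_0)<0$, then \eqref{eq} has no strong solution on $[0,\infty)$.
\end{theorem}

We have $a_*(|\xi|^2)=2$, which gives Glassey's range $\kappa>4/n$. Other values are estimated in Section \ref{app}.

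\begin{remark}\rm
Several cases are left open. The symbols $|\xi|$ and $\sqrt{1+|\xi|^2}$ and the real second order equations of \cite{GPW} are not covered. For $\phi=|\xi|^m$, (H3) excludes $m$ close to $1$, and if $m\ne2$ our blow-up range starts above the mass-critical power $2m/n$. Without (H4) we do not prove uniqueness.
\end{remark}

The proof of Theorem \ref{t1} uses the quantity
\[
tE(u)-(Au,u)+\int t\,g(x/t)|u|^2dx,\qquad A=\tfrac12(x\cdot D+D\cdot x).
\]
For $\phi=|\xi|^2$ this is the pseudo-conformal energy divided by $t$. In general, the symbol of its quadratic part is nonnegative by Young's inequality, and that of its time derivative is nonpositive by the convexity of $g$. In this it resembles the propagation observables of linear scattering theory \cite{DG}. The difficulty is that quantization produces errors of exactly the critical size near zero frequency. We make them small by flattening the weight on a large region. Theorem \ref{t3} uses the same weight, centered at a future time.

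We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of $L^2$, and $\jb x=(1+|x|^2)^{1/2}$. The letter $\sigma$ denotes small positive constants. We fix $\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le1$.

Section \ref{pos} contains the operator inequalities. We prove decay in Section \ref{dec}, scattering in Section \ref{sc} and blow-up in Section \ref{bl}. Section \ref{app} treats concrete equations.

\section{Positivity Estimates}\label{pos}

Put $\phi_\lambda=\max_{|\xi|=\lambda}\phi$ and $\tilde g=x\cdot\nabla g-g$. By (H1), $\phi(\xi)\sim\phi_\lambda$ when $|\xi|\sim\lambda$. The function $\phi$ is $C^1$, strictly convex and superlinear, so $\nabla g$ is the inverse of $\nabla\phi$. Since $\tilde\phi(\xi)=\int_0^1s\,\xi^T\nabla^2\phi(s\xi)\xi\,ds$,
\begin{equation}\label{leg}
g(\nabla\phi(\xi))=\tilde\phi(\xi)\sim\phi(\xi)\sim|\xi||\nabla\phi(\xi)|.
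\end{equation}
From $\nabla^2g(\nabla\phi)=(\nabla^2\phi)^{-1}$ we see that $g$ also satisfies (H1) and (H2). By (H3) and Young's inequality,
\begin{equation}\label{young}
g(sx)\lesssim s^{m'}g(x)\ \ (s\ge1),\qquad |x||\xi|+|\nabla g(x)||\nabla\phi(\xi)|\lesssim g(x)+\phi(\xi).
\end{equation}

Call $\phi$ \emph{normalized} if $\phi_1=1$. Given $t>0$, choose $\lambda$ with $t\phi_\lambda=1$ and set
\[
\phi^t(\xi)=t\phi(\lambda\xi),\qquad g^t(x)=t\,g\big(x/(\lambda t)\big),\qquad u^t(x)=\lambda^{-n/2}u(x/\lambda).
\]
Then $\phi^t$ is normalized, satisfies (H1)--(H3) with the same constants, and has Legendre transform $g^t$. The unitary map $u\mapsto u^t$ turns $t\phi(D)$, $tg(x/t)$, $A$ into $\phi^t(D)$, $g^t$, $A$. In the rest of this section $\phi$ is normalized, and constants depend only on those in (H1)--(H3).

Write $\phi_s=\chi\phi$, $\phi_r=(1-\chi)\phi$, and split $g$, $\tilde\phi$, $\tilde g$ in the same way. Put
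\[
h=\jb x^{-1}\jb\xi^{-1},\qquad W=1+\phi_r(\xi)+g_r(x).
\]
By \eqref{young}, $Wh\gtrsim1$ and $(1+\phi_r)(1+g_r)h\lesssim W$. Let $S(\mu)$ be the class of symbols with
\[
|\partial_x^\alpha\partial_\xi^{\alpha'}r|\le C_{\alpha,\alpha'}\,\mu\jb x^{-|\alpha|}\jb\xi^{-|\alpha'|}.
\]
A \emph{weight} is a positive function $\mu\in S(\mu)$ with $\mu(0,0)\sim1$. We use the following facts on the Weyl quantization $\Op$ \cite[\S\S18.5--18.6]{Ho}. Symbols in $S(1)$ give bounded operators on $L^2$. If $r_j\in S(\mu_j)$, then the product and the commutator of $\Op(r_1)$ and $\Op(r_2)$ have symbols in
\[
r_1r_2+\tfrac1{2i}\{r_1,r_2\}+S(\mu_1\mu_2h^2)\quad\text{and}\quad\tfrac1i\{r_1,r_2\}+S(\mu_1\mu_2h^3).
\]
Each bound depends on finitely many seminorms of the symbols and weights.

\begin{lemma}\label{l1}
Let $\mu\ge1$ and $\nu$ be weights with $\mu h\lesssim\nu\lesssim\mu$. Let $\beta\in S(\mu^{1/2})$ be real and vector valued, with $|\beta|^2\ge c\mu$ wherever $\nu\ge C$. Put $\|u\|_\beta=\|\Op(\beta)u\|+\|u\|$.\\
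{\rm(i)} $\|\Op(r)u\|\lesssim\|u\|_\beta$ if $r\in S(\nu^{1/2})$, or if $r=e\cdot\beta$ with $e\in S(1)$.\\
{\rm(ii)} $|(\Op(r)u,u)|\lesssim\|u\|_\beta^2$ if $r\in S(\nu)$.\\
{\rm(iii)} If $r\in S(\nu^{1/2}h^{1/2})$ in (i), or $r\in S(\nu h^{1/2})$ in (ii), then $\|u\|_\beta$ may be replaced by $\varepsilon\|u\|_\beta+C_\varepsilon\|u\|$.\\
{\rm(iv)} $(\Op(|\beta|^2)u,u)+C\|u\|^2\sim\|u\|_\beta^2$ for $C$ large.
\end{lemma}
\begin{proof}
Let $r\in S(\nu^{1/2}h^k)$. A cutoff in $|\beta|^2/\mu$ gives $r=r_0+e\cdot\beta$ with $r_0\in S(1)$ and $e\in S(\nu^{1/2}\mu^{-1/2}h^k)$. The operator $\Op(e\cdot\beta)-\Op(e)\cdot\Op(\beta)$ has symbol in $S(\nu^{1/2}h^{k+1})$. After finitely many repetitions the remainder is bounded. If $e\in S(1)$, the first remainder lies in $S(\mu^{1/2}h)\subset S(\nu^{1/2})$. This proves (i).

For (ii), write $\Op(r)=\Op(\nu^{1/2})\Op(r\nu^{-1/2})$ modulo $S(\nu h)$, use (i) and repeat. For (iii), cut $r$ off to a large ball; the rest has small seminorms in the class of (i) or (ii). Finally, $\Op(|\beta|^2)-\Op(\beta)\cdot\Op(\beta)$ has symbol in $S(\mu h^2)\subset S(\nu h)$, so (iv) follows from (iii).
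\end{proof}

We use two norms:
\[
\|u\|_X^2=((1+\phi(D)+g)u,u),\qquad \|u\|_Y=\|\Op(b)u\|+\|u\|,
\]
where
\[
b=\frac{W^{1/2}\,(\nabla\phi_r(\xi)-x)}{(1+|x|^2+|\nabla\phi_r(\xi)|^2)^{1/2}} .
\]
Lemma \ref{l1} applies to $X$, with $\mu=\nu=W$ and $\beta=((1+\phi_r)^{1/2},(1+g_r)^{1/2})$. In particular $\|u\|_Y\lesssim\|u\|_X$, and $(Au,u)$ is defined on $X$. It also applies to $Y$, with $\mu=W$ and $\nu=Wh$. Indeed $Wh\sim1$ where $\jb x\sim\jb{\nabla\phi_r}$, and $|b|^2\sim W$ elsewhere. We compute with Schwartz functions and extend to $X$ by density.

The norm of $Y$ measures the distance to $\Gamma=\{x=\nabla\phi_r(\xi)\}$. For a fixed large $R_0$, let $\rho\in S(1)$ be a cutoff supported in $\{|x|\ge R_0,\ |\nabla\phi_r-x|\le|x|/2\}$ and equal to $1$ on $\{|x|\ge2R_0,\ |\nabla\phi_r-x|\le|x|/4\}$.

\begin{lemma}\label{l2}
{\rm(i)} Let $r$ vanish on $\Gamma$ outside a fixed compact set. Then
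\begin{align*}
\|\Op(r)u\|&\lesssim\|u\|_Y&&\text{if }r\in S(W^{1/2}),\\
|(\Op(r)u,u)|&\lesssim\|u\|_Y\|u\|_X&&\text{if }r\in S(W).
\end{align*}
In particular,
\begin{equation}\label{XY}
\|(1+g)^{1/2}\chi(D/8)u\|\lesssim\|u\|_Y,\qquad\|u\|_X^2\lesssim\|u\|_Y^2+(\phi(D)u,u).
\end{equation}
{\rm(ii)} Outside a compact set, each of the symbols
\[
\ell=\phi_r-x\cdot\xi+g_r,\qquad d=\tilde\phi_r+\tilde g_r-\nabla\phi_r\cdot\nabla g_r
\]
has the form $|\cA b|^2$, where $\cA$ is a real matrix with $\cA,\cA^{-1}\in S(1)$.
\end{lemma}
\begin{proof}
(i) Let $r\in S(\mu)$. Use Taylor's formula in $x$ on the support of $\rho$, and divide by $|b|^2$ on the support of $1-\rho$. This gives $r=e\cdot b$ modulo $C_c^\infty$, with $e\in S(\mu W^{-1/2})$. Both estimates now follow from Lemma \ref{l1}. For \eqref{XY}, take $r=(1+g_r)^{1/2}\chi(\xi/8)$ and $r=(1+g_r(x))^{1/2}-(1+g_r(\nabla\phi_r))^{1/2}$.

(ii) If one of $x,\xi$ is bounded and the other is large, then $\ell\sim d\sim|b|^2\sim W$. If $|x|,|\xi|\ge2$ and $v=\nabla\phi(\xi)$, then
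\[
\ell=g(x)-g(v)-\nabla g(v)\cdot(x-v),\qquad d=g(v)-g(x)-\nabla g(x)\cdot(v-x).
\]
Both have the form $(v-x)^T\mathcal M(v-x)$, where $\mathcal M$ is a weighted average of $\nabla^2g$ over the segment $[x,v]$. On the support of $\rho$, $\mathcal M$ is a matrix symbol comparable to $W|x|^{-2}I$. If $|v-x|\ge|x|/4$, then half of the segment lies at distance $\gtrsim|x|+|v|$ from the origin, so again $\ell\sim d\sim|b|^2\sim W$. Patching with $\rho$, each symbol equals $b^T\mathcal M'b$ with $\mathcal M'\in S(1)$ uniformly positive definite. Take $\cA=\mathcal M'^{1/2}$.
\end{proof}

The next lemma deals with the singularity of $\phi$ at the origin. It is the only place where $m'<n+2m$ is used.

\begin{lemma}\label{l3}
Let $G(x)$ be a weight with $G\sim1+\min(g,R')$, where $1\le R'\le\infty$. Let $f(x)\in S(G)$ be real and supported in $|x|\ge R\ge1$. Then
\[
|([\phi_s(D),f]u,u)|\lesssim R^{-\sigma}\big(\|G^{1/2}\chi(D/8)u\|^2+\|u\|^2\big).
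\]
\end{lemma}
\begin{proof}
The symbol $f$ is $O(R^{-1})$ in $S(\jb xG)$. Hence $\chi(D/2)f(1-\chi(D/8))$ has norm $O(R^{-1})$, and we may replace $u$ by $\chi(D/8)u$ on the left.

Since $|\partial^\alpha\phi_s|\lesssim|\xi|^{m-|\alpha|}$, the kernel $k$ of $\phi_s(D)$ satisfies $|k(z)|\lesssim\jb z^{-n-m}$. It remains to bound the operator with kernel
\[
|k(x-y)||f(x)-f(y)|\,G(x)^{-1/2}G(y)^{-1/2}.
\]
By symmetry we may assume $|x|\ge|y|$, and then $|x|\ge R$. If $|x-y|\le|x|/2$, the kernel is $O(R^{-1}\jb{x-y}^{1-n-m})$, and $m>1$. Otherwise, by \eqref{young}, it is $O(|x|^{-n-m+m'/2}\jb y^{-m'/2})$. This part has Hilbert--Schmidt norm $O(R^{-\sigma})$ because $m'<n+2m$.
\end{proof}

We now flatten the weight. Choose smooth $\vartheta_1,\vartheta_2\ge0$ with $\vartheta_1^2+\vartheta_2^2=1$, $\vartheta_2$ nondecreasing, $\vartheta_2=0$ on $[0,1]$ and $\vartheta_2=1$ on $[2,\infty)$. For large $M$ put
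\[
\Psi_M(s)=\int_0^s\vartheta_2(s'/M)^2ds',\qquad f_M=\Psi_M(g),\qquad\theta_j=\vartheta_j(g/M).
\]
Then $0\le g-f_M\le2M$, and $f_M$ is bounded in $S(1+g_r)$. Define
\[
L=\phi(D)-A+g,\qquad\cD_M=\tilde\phi(D)+\theta_2^2\tilde g-i[\phi(D),f_M].
\]

\begin{proposition}\label{p1}
There is $M_0$ such that, for $M\ge M_0$ and $u\in X$,
\begin{align}
(Lu,u)+C\|u\|^2&\sim\|u\|_Y^2,\label{L}\\
(\cD_Mu,u)&\ge-CM^{-\sigma}\|u\|_Y^2,\label{DM}\\
(\cD_{M_0}u,u)&\ge c\|u\|_Y^2-C\|u\|^2.\label{D0}
\end{align}
\end{proposition}
\begin{proof}
Since $L-\Op(\ell)$ is bounded, \eqref{L} follows from Lemma \ref{l2}(ii) and Lemma \ref{l1}(iv).

Write $T_1\equiv T_2$ if $|((T_1-T_2)u,u)|\lesssim M^{-\sigma}\|u\|_Y^2$. The functions $f_M$, $\theta_2$ and $1-\theta_1$ are supported in $|x|\ge R\sim M^{1/m'}$. Their seminorms therefore gain $R^{-1/2}$ when the weight is multiplied by $\jb x^{1/2}$. Consequently the second order remainders below are $O(M^{-\sigma})$ in $S(Wh)$, and Lemma \ref{l1}(ii) applies to them. Together with Lemma \ref{l3} and \eqref{XY}, this gives
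\begin{equation}\label{comm}
i[\phi(D),f_M]\equiv\Op(\theta_2^2\nabla\phi_r\cdot\nabla g_r).
\end{equation}

Next we use the localization formula
\[
\tilde\phi(D)=\sum_j\theta_j\tilde\phi(D)\theta_j+\frac12\sum_j[\theta_j,[\theta_j,\tilde\phi(D)]].
\]
The double commutators are $\equiv0$. For $\tilde\phi_r$ they are second order remainders. For $\tilde\phi_s$ we have $\|[\theta_j,\tilde\phi_s(D)]\|\lesssim\|\nabla\theta_j\|_\infty\lesssim R^{-1}$, since the kernel has a finite first moment. Also $\theta_2\tilde\phi_s(D)\theta_2\equiv0$, because
\[
\|\chi(D/8)\theta_2u\|\lesssim M^{-1/2}\|g^{1/2}\chi(D/8)u\|+R^{-1}\|u\|.
\]
Hence $\cD_M\equiv\theta_1\tilde\phi(D)\theta_1+\Op(\theta_2^2d)$. For large $M$ we have $d=|\cA b|^2$ on the support of $\theta_2$. Thus
\begin{equation}\label{Q}
\begin{gathered}
|(\cD_Mu,u)-Q_M(u)|\lesssim M^{-\sigma}\|u\|_Y^2,\\
Q_M(u)=\|\tilde\phi(D)^{1/2}\theta_1u\|^2+\|\Op(\theta_2\cA b)u\|^2 .
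\end{gathered}
\end{equation}
This proves \eqref{DM}.

Finally, choose $K$ with $\phi_K=M$ and write
\[
b=(\theta_2\cA^{-1})(\theta_2\cA b)+e\,(1+\phi_r)^{1/2}\theta_1+\theta_1^2b\,\chi(\xi/K),
\]
where $e=\theta_1b(1+\phi_r)^{-1/2}(1-\chi(\xi/K))$ is bounded in $S(1)$ uniformly in $M$. The last term has compact support. Quantizing, and using Lemma \ref{l1}(iii) for the remainder in $S(W^{1/2}h)$, we get
\[
\|u\|_Y^2\le CQ_M(u)+C_M\|u\|^2
\]
with $C$ independent of $M$. With \eqref{Q} this gives \eqref{D0} for large $M_0$.
\end{proof}

\section{Decay Estimate}\label{dec}

From now on $u^\tau$ is the rescaling of $u(t)$ with parameter $\tau$. Norms and operators applied to $u^\tau$ are those of Section \ref{pos} for the symbol $\phi^\tau$.

For weak or strong solutions, and real smooth $f(t,x)$ which is independent of $x$ for large $|x|$, we have
\begin{equation}\label{mass}
\frac d{dt}(fu,u)=((\partial_tf+i[\phi(D),f])u,u).
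\end{equation}
Indeed, $fu$ lies in $\cH\cap L^q$, $\partial_tu$ lies in its dual, and the nonlinear term drops out. In particular the mass is conserved. Strong solutions also conserve $E$.

\begin{lemma}\label{l4}
Let $u$ be a strong solution on a compact interval, with initial value in $\Sigma$. Then $u$ is bounded in $\Sigma$, and
\begin{equation}\label{vir}
\frac d{dt}(Au,u)=(D\cdot\nabla\phi(D)u,u)\pm aP(u).
\end{equation}
If $\tau=\tau(t)>0$ is affine and $M\ge M_0$, then
\begin{equation}\label{wt}
\tau\frac d{dt}\int\Psi_M(\tau g(x/\tau))|u|^2dx=\big((i[\phi^\tau(D),f_M]-\tau'\theta_2^2\,\widetilde{g^\tau})u^\tau,u^\tau\big).
\end{equation}
\end{lemma}
\begin{proof}
For the first claim we may assume that $\phi$ is normalized. Apply \eqref{mass} to $f=f_{M_0}-f_R$, where $R\ge2M_0$. Then $1+f\sim1+\min(g,R)$, and \eqref{young} gives $(1+\phi_r)(1+f)h\lesssim1+\phi_r+f$. By Lemma \ref{l3}, and Lemma \ref{l1} with $\mu=\nu=2+\phi_r+f$,
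\[
\Big|\frac d{dt}(fu,u)\Big|\lesssim((1+\phi(D)+f)u,u)
\]
uniformly in $R$. Gronwall's inequality shows that $u$ is bounded in $\Sigma$.

For \eqref{wt}, use \eqref{mass} with $\Psi_M-\Psi_R$ in place of $\Psi_M$, and note that $\partial_\tau(\tau g(x/\tau))=-\tilde g(x/\tau)$. The forms involving $\Psi_R$ are uniformly bounded on $X$ and tend to zero on Schwartz functions, so we may let $R\to\infty$.

For \eqref{vir}, replace $x$ by $Z_R=x\chi(x/R)$ in $A$. Since $u\in C(H^1)\cap C^1(L^2)$, the resulting form can be differentiated. The nonlinear term is $\pm\frac\kappa q\int\operatorname{div}Z_R\,|u|^q$, which tends to $\pm aP$. In the linear term, the part from $\phi_r$ has symbol bounded in $S(1+\phi_r)$, and $[\phi_s(D),Z_R]$ is uniformly bounded on $L^2$. So we may again let $R\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}: existence, uniqueness and (a)}]
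We shift time so that the data are given at $t=1$.

\textbf{Step 1.} Let $u$ be a global strong solution with data in $\Sigma$. Put
\[
\Lambda_M(t)=tE(u)-(Au,u)+\int\Psi_M(tg(x/t))|u|^2dx .
\]
Then $\Lambda_M=(Lu^t,u^t)+tP+O(M)$ and $\Lambda_M(1)\le C$. By Lemma \ref{l4},
\begin{equation}\label{mono}
t\Lambda_M'=-(\cD_Mu^t,u^t)-(a-1)\,tP .
\end{equation}
Let $\Lambda=\Lambda_{M_0}+C$ with $C$ large. By \eqref{L}, $\Lambda\ge tP$ and $\Lambda\sim1+\|u^t\|_Y^2+tP$.

If $a\le1$, then \eqref{D0} gives $t\Lambda'\le(1-a)\Lambda+C$. Hence $\Lambda\lesssim t^{1-a}$ for $a<1$, and $\Lambda\lesssim1+\log t$ for $a=1$. This is (a) for $\kappa\le2/n$.

If $a>1$, then $t\Lambda'\le-c\Lambda+C$. With \eqref{XY} we obtain
\begin{equation}\label{bd}
tP(u(t))+\|u^t\|_Y^2\lesssim1,\qquad\|u^t\|_X^2\lesssim t .
\end{equation}
Now integrate \eqref{mono} for an arbitrary $M\ge M_0$. By \eqref{DM}, \eqref{bd} and $\Lambda_M\ge-CM$,
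\begin{equation}\label{avg}
\int_1^TP(u(t))\,dt\le CM+CM^{-\sigma}\log T .
\end{equation}

\textbf{Step 2.} Fix an integer $N>n/2$ with $\phi\lesssim\jb\xi^{2N}$ and $2N\ge m$, and let $\phi_{(\varepsilon)}=\phi+\varepsilon|\xi|^{2N}$. These symbols satisfy (H1)--(H3) uniformly, and their Legendre transforms increase to $g$ as $\varepsilon\downarrow0$. Choose Schwartz data $u_{0,\varepsilon}\to u_0$ in $\Sigma$ with $\varepsilon\|u_{0,\varepsilon}\|_{H^N}^2\to0$.

The equation with symbol $\phi_{(\varepsilon)}$ and the Lipschitz nonlinearity $\min(|u|,R)^\kappa u$ has a global strong solution $u_\varepsilon$ \cite[Ch.~4]{CH}. Its energy bounds $\|u_\varepsilon\|_{H^N}$, hence $\|u_\varepsilon\|_\infty$, independently of $R$. So the truncation is inactive for large $R$, and Step 1 applies uniformly in $\varepsilon$.

The $u_\varepsilon$ are bounded in $L^\infty(\cH\cap L^q)$ and equicontinuous in a negative Sobolev space. A subsequence converges for every $t$, weakly and in $L^2_{\rm loc}$, to a weak solution $u$ with $E(u(t))\le E(u_0)$. The bounds in (a), \eqref{bd} and \eqref{avg} pass to the limit by lower semicontinuity. For the $Y$ norm, note that for fixed $t$ the symbols $b$ converge locally smoothly and stay bounded in a fixed class $S(h^{-k})$. Hence $\Op(b)$ converges on each Schwartz function.

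\textbf{Step 3.} Assume (H4). If $m_1>n$, then $\cH\subset L^\infty$, and uniqueness follows from Gronwall's inequality in $L^2$.

Let $m_1\ge2$. By (H1), (H2) and stationary phase, the part of $e^{-it\phi(D)}$ at frequency $\lambda\ge1$ has kernel bounded by
\[
C\lambda^n(1+|t|\phi_\lambda)^{-n/2}\lesssim|t|^{-n/m_1}.
\]
The low frequency part has a bounded kernel. Interpolation and the Littlewood--Paley inequality give $\|e^{-it\phi(D)}\|_{L^{q'}\to L^q}\lesssim|t|^{-n\kappa/(m_1q)}$ for $|t|\le1$, and $n\kappa<m_1q$ by (H4). The difference $z$ of two weak solutions thus satisfies
\[
\|z(t)\|_q\lesssim\int_1^t(t-s)^{-n\kappa/(m_1q)}\|z(s)\|_q\,ds,\qquad 1\le t\le2 .
\]
So $z=0$ on this interval, and then for all times.
\end{proof}

\section{Scattering}\label{sc}

We first show that a function controlled in $Y$ is close to one whose free evolution decays in $L^q$ with no loss.

\begin{lemma}\label{l5}
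Let $\phi$ be normalized. For each $\varepsilon>0$ there is an operator $\Pi$ such that $\|(1-\Pi)U\|\le\varepsilon\|U\|_Y$ and
\begin{equation}\label{Lq}
\|e^{-i(\tau-1)\phi(D)}\Pi U\|_q\le C_\varepsilon\tau^{-a/q}\|U\|_q,\qquad\tau\ge1 .
\end{equation}
The constant $C_\varepsilon$ is uniform in $\phi$.
\end{lemma}
\begin{proof}
Let $\sum_\lambda\chi_\lambda^2=1$ be a dyadic partition of $\R^n\setminus\{0\}$, and put $\delta_\lambda=\lambda(1+\phi_\lambda)^{-1/2}$. Let $\omega$ be even, with $0\le\omega\le1$, $\omega(0)=1$, and $\hat\omega\in C_c^\infty$ supported near $0$. For large $K$ define
\[
\Pi=\sum_{\lambda\ge1/K}\chi_\lambda(D)e^{-i\phi(D)}\omega(\delta_\lambda x/K)e^{i\phi(D)}\chi_\lambda(D).
\]
Then $0\le\Pi\le1$.

\textbf{Step 1.} Let $J=e^{-i\phi(D)}xe^{i\phi(D)}=x-\nabla\phi(D)$ and $\delta(\xi)=\jb\xi(1+\phi_r)^{-1/2}$. Put $\|V\|_*=\|\delta(D)JV\|+\|V\|$. Since $\delta_\lambda\le\lambda$, we have $\sum\delta_\lambda^2\|J\chi_\lambda(D)V\|^2\lesssim\|V\|_*^2$. Also $\chi\hat V$ is bounded in $H^1$ by $C\|V\|_*$. So by Sobolev's inequality the part of $V$ at frequencies $\lesssim1/K$ has norm $O(K^{-\sigma}\|V\|_*)$. As $1-\omega(z)\lesssim|z|^2$,
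\[
\|(1-\Pi)V\|^2\le((1-\Pi)V,V)\lesssim K^{-\sigma}\|V\|_*^2 .
\]

Write $U=U_1+U_2$ with $U_1=\Op(\rho)U$. On the support of $\rho$ we have $\delta(\xi)|x|\sim W^{1/2}$. Lemmas \ref{l1} and \ref{l2} therefore give
\[
\|U_1\|_*+\|\jb x^{1/2}U_2\|+\|\jb D^{1/2}U_2\|\lesssim\|U\|_Y .
\]
Thus $U_2$ is within $CR^{-1/2}\|U\|_Y$ of $\chi(D/R)\chi(x/R)U_2$, whose norm $\|\cdot\|_*$ is at most $C_R\|U\|_Y$. Choosing first $R$ and then $K$ large gives $\|(1-\Pi)U\|\le\varepsilon\|U\|_Y$.

\textbf{Step 2.} Constants may now depend on $K$. By interpolation with $L^2$, it suffices to prove \eqref{Lq} with $L^\infty$ norms and the factor $\tau^{-n/2}$.

Let $H_\lambda$ be the Fourier transform of $\omega(\delta_\lambda x/K)e^{i\phi(D)}\chi_\lambda(D)U$. It has the form $H_\lambda(\xi)=\int k(\xi,y)U(y)dy$, where $k$ is an integral over $|\eta-\xi|\lesssim\delta_\lambda$ with phase $\phi(\eta)-y\cdot\eta$. For $|\alpha|\ge2$ we have $\delta_\lambda^{|\alpha|}|\partial^\alpha\phi|\lesssim1$. Integration by parts therefore gives $|\partial_\xi^\alpha k|\lesssim\delta_\lambda^{-|\alpha|}\jb{\delta_\lambda(y-\nabla\phi(\xi))}^{-n-1}$, and so
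\[
|\partial^\alpha H_\lambda|\lesssim\delta_\lambda^{-n-|\alpha|}\|U\|_\infty .
\]

The term with index $\lambda$ in \eqref{Lq} is a constant times $\int e^{i(x\cdot\xi-\tau\phi)}\chi_\lambda H_\lambda\,d\xi$. Split it smoothly into cubes of side $\delta'=c\,\delta_\lambda\tau^{-1/2}$, with centers $\xi_j$. The same integration by parts bounds it by
\[
C\tau^{-n/2}\|U\|_\infty\sum_j\jb{\delta'(x-\tau\nabla\phi(\xi_j))}^{-n-3}.
\]
By (H2) the points $\delta'\tau\nabla\phi(\xi_j)$ are uniformly separated, so the sum is bounded. Unless $|x|\sim\tau\phi_\lambda/\lambda$, all these points are at distance $\gtrsim\phi_\lambda^{1/2}$ from $\delta'x$, and the sum is $O(\phi_\lambda^{-1})$. By (H3), $|x|\sim\tau\phi_\lambda/\lambda$ holds for boundedly many $\lambda$, and $\sum_{\lambda\ge1/K}\phi_\lambda^{-1}\lesssim1$. Summing in $\lambda$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}(b) and (c)}]
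Put $z(t)=e^{it\phi(D)}u(t)$.

\textbf{Step 1.} Let $a>1$. We prove convergence in $L^2$ by the duality argument of \cite{TY}. Fix $\varepsilon>0$ and $T\ge1$. Apply Lemma \ref{l5} to $\phi^T$ and $u^T$, and scale back. By \eqref{bd} we get $\varphi$ with
\[
\|z(T)-\varphi\|\lesssim\varepsilon,\qquad\|e^{-is\phi(D)}\varphi\|_q\le C_\varepsilon(T/s)^{a/q}\|u(T)\|_q\quad(s\ge T).
\]
Truncating the sum in $\Pi$, we may assume that $\hat\varphi$ has compact support. For $t\ge T$, Duhamel's formula and \eqref{bd} give
\[
|(z(t)-z(T),\varphi)|\le C_\varepsilon\|u(T)\|_q\int_T^\infty s^{-1/q'}(T/s)^{a/q}ds\le C_\varepsilon\big(TP(u(T))\big)^{1/q}.
\]
The integral converges because $a>1$. By conservation of mass,
\[
\|z(t)-z(T)\|^2=2\operatorname{Re}(z(T)-z(t),z(T))\le C\varepsilon+C_\varepsilon\big(TP(u(T))\big)^{1/q}.
\]
Since $M$ is arbitrary in \eqref{avg}, we have $\liminf_{T\to\infty}TP(u(T))=0$. Hence $z(t)$ has a limit $u_+$ in $L^2$.

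\textbf{Step 2.} We show that no energy escapes to high frequencies. As in \cite{BGTV}, this comes from tightness of a rescaled moment. For $R'>R\ge M_0$, let $G=(\Psi_R-\Psi_{R'})(g(x/t))$. After rescaling, $tG$ becomes $f=f_{Rt}-f_{R't}$, and \eqref{mass} reads
\[
\frac d{dt}(Gu,u)=t^{-2}\big((i[\phi^t(D),f]-x\cdot\nabla f)u^t,u^t\big).
\]
By \eqref{comm}, the operator on the right equals $\Op((\nabla\phi^t_r-x)\cdot\nabla f)$ up to a form bounded on $Y$. This symbol is bounded in $S(W)$ and vanishes on $\Gamma$. By Lemma \ref{l2}(i) and \eqref{bd}, the right side is $O(t^{-3/2})$, uniformly in $R$ and $R'$. Let $R'\to\infty$.

The symbol $\Psi_{Rt}(g^t(x))-\Psi_{Rt}(\widetilde{\phi^t}(\xi))$ is also bounded in $S(W)$, and it vanishes on $\Gamma$ by \eqref{leg}. Using Lemma \ref{l2}(i) once more, we obtain for $t\ge T$
\[
(\Psi_R(\tilde\phi(D))u(t),u(t))\le\int\Psi_R(g(x/T))|u(T)|^2dx+CT^{-1/2}.
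\]
The right side is small if first $T$ and then $R$ is large. Since $\tilde\phi\sim\phi$, the high frequencies of $z(t)$ are uniformly small in $\cH$. With Step 1 this proves (b).

\textbf{Step 3.} For (c) we follow \cite{St,Ba}. Suppose that $z(t)\to u_+$ in $L^2$. Then $u_+\ne0$ by conservation of mass. Let $T_tv(y)=t^{n/2}e^{-itg(y)}v(ty)$. If $\hat\varphi\in C_c^\infty(\R^n\setminus\{0\})$, stationary phase gives
\[
T_te^{-it\phi(D)}\varphi\to\mathcal W\varphi:=e^{-i\pi n/4}(\det\nabla^2g)^{1/2}\,\hat\varphi(\nabla g)
\]
in every $L^r$, $2\le r\le\infty$. The map $\mathcal W$ is unitary on $L^2$, so $T_tu(t)\to v_+=\mathcal Wu_+$ in $L^2$. Either $\kappa\le1$, or $a<1$ and $T_tu(t)$ is bounded in $L^q$ by (a). In both cases
\[
it^a\frac d{dt}(z(t),\varphi)=t^a(|u|^\kappa u,e^{-it\phi(D)}\varphi)\to(|v_+|^\kappa v_+,\mathcal W\varphi).
\]
Choose $\varphi$ so that the limit is not zero. Since $a\le1$, $(z(t),\varphi)$ is unbounded, a contradiction.
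\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t2}}]
By (H4), $\cH\subset L^q$. Steps 2 and 3 of Section \ref{dec} give a unique weak solution for every $u_0\in\cH$, in both time directions. Solving backward turns the energy inequality into an equality. By compactness and uniqueness, $u(t)$ depends weakly continuously on $u_0\in\cH$.

Let $\hat\varphi\in C_c^\infty(\R^n\setminus\{0\})$. By H\"older's inequality and linear decay,
\[
\Big|\frac d{dt}(z(t),\varphi)\Big|\le\int|u|^{1+\kappa}|e^{-it\phi(D)}\varphi|\,dx\lesssim t^{-n\min(\kappa,1)/2},
\]
uniformly for bounded sets of data. This is integrable. So $z(t)$ has a weak limit $u_+$ in $\cH$, as observed for $\phi=|\xi|^2$ in \cite{Na}, and $u_0\mapsto(u_+,\varphi)$ is continuous. Hence
\[
\mathcal N(u_0)=\|u_0\|^2+E(u_0)-\|u_+\|_\cH^2\ge0
\]
is upper semicontinuous, and its zero set is a $G_\delta$. Since $\|z(t)\|_\cH^2+P(u(t))=\|u_0\|^2+E(u_0)$, the equality $\mathcal N(u_0)=0$ implies \eqref{scat}. By Theorem \ref{t1}, $\mathcal N$ vanishes on the dense set $\Sigma$.
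\end{proof}

\section{Blow-up}\label{bl}

Let $a>a_*(\phi)$ and put $\psi=a\phi-\xi\cdot\nabla\phi$. Take $a_1<a$ in \eqref{astar}, increase $\gamma$ slightly, and substitute $x=\nabla\phi(\eta)$. By \eqref{leg}, there are $\gamma,c_0>0$ such that
\begin{equation}\label{strict}
\gamma g(x)+x\cdot\xi+\gamma^{-1}\psi(\xi)-\nabla g(x)\cdot\nabla\phi(\xi)\ge c_0(g(x)+\phi(\xi)).
\end{equation}
In particular $\psi\gtrsim\phi$. The same inequality holds for every $\phi^\tau$.

\begin{lemma}\label{l6}
Let $\phi$ be normalized and satisfy \eqref{strict}. There are $\varepsilon>0$, $M\ge M_0$ and $C_1$, uniform in $\phi$, such that as forms on $X$
\[
i[\phi(D),f_M]+\varepsilon\theta_2^2\tilde g-\gamma^{-1}\psi(D)\le\gamma f_M+A+C_1 .
\]
\end{lemma}
\begin{proof}
Consider the symbol
\[
p=\gamma f_M+x\cdot\xi+\gamma^{-1}(1-\chi(\xi))\psi-\theta_2^2\nabla\phi_r\cdot\nabla g_r-\varepsilon\theta_2^2\tilde g ,
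\]
which is bounded in $S(W)$ uniformly in $M$. For small $\varepsilon$ we have $p\ge cW$ outside a compact set depending on $M$, with $c$ independent of $M$. Where $g\ge2M$ this follows from \eqref{strict}. Where $g\le2M$, the term $\psi$ dominates for large $\xi$.

Replace $p$ by $W$ on this compact set, using a cutoff $\chi(x/K)\chi(\xi/K)$. Lemma \ref{l1}(i) and (iv), applied to the square root of the new symbol, give
\[
(\Op(p)u,u)\ge c\|u\|_X^2-C_M\|u\|^2 ,
\]
again with $c$ independent of $M$. By \eqref{comm}, the remaining error is at most $CM^{-\sigma}\|u\|_X^2+C\|u\|^2$. Take $M$ large.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t3}}]
Suppose that $u$ is a global strong solution. By \eqref{vir},
\begin{equation}\label{vir2}
\frac d{dt}(Au,u)=aE-(\psi(D)u,u)\le aE<0 .
\end{equation}
So there is $t_0$ with $(Au,u)+C_1\|u_0\|^2<0$ at time $t_0$. With $\varepsilon$ and $M$ from Lemma \ref{l6}, put $\tau=\tau_0-\varepsilon(t-t_0)$ and
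\[
\Theta(t)=\int\Psi_M(\tau g(x/\tau))|u|^2dx+\gamma^{-1}\big((Au,u)+C_1\|u_0\|^2\big).
\]
Since $\tau g(x/\tau)$ decreases to $0$ as $\tau\to\infty$, we can choose $\tau_0$ so large that $\Theta(t_0)<0$. By \eqref{wt}, \eqref{vir2} and Lemma \ref{l6} for $\phi^\tau$,
\[
\tau\Theta'\le\gamma\Theta+\gamma^{-1}a\tau E\le\gamma\Theta .
\]
Hence $\Theta(t)<0$ for $t_0\le t<t_*=t_0+\tau_0/\varepsilon$.

As $t\to t_*$, the form $(Au,u)$ stays bounded by Lemma \ref{l4}. On the other hand, $\tau g(x/\tau)\to\infty$ for $x\ne0$, and $u(t)\to u(t_*)\ne0$ in $L^2$. Fatou's lemma gives $\Theta(t)\to\infty$, a contradiction.
\end{proof}

\begin{remark}\label{r3}\rm
Suppose that the domain of $\phi(D)$ is contained in $L^\infty$, and that $u_0$ belongs to it. The truncation used in Section \ref{dec} gives a strong solution which continues as long as it stays bounded. Theorem \ref{t3} then says that $\|u(t)\|_\infty$ becomes unbounded in finite time.
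\end{remark}

\section{Application}\label{app}

We first estimate $a_*$ for powers. Put
\[
c_m=\sup_{r,s>0}\frac{|r^{m-1}s-rs^{m-1}|}{r^m+s^m}=\sup_{z>0}\frac{\sinh(|m-2|z)}{\cosh(mz)}\le\frac{|m-2|}m .
\]
For $\phi=|\xi|^m$, the left side of \eqref{astar} is at most $mc_m(|\xi|^m+|\eta|^m)$. Taking $\gamma=mc_m/(m-1)$ when $m\ne2$, we get
\begin{equation}\label{am}
a_*(|\xi|^m)\le m+\frac{m^2c_m^2}{m-1}\le m+\frac{(m-2)^2}{m-1}.
\end{equation}

1 (Fourth order Schr\"odinger equation). Consider
\begin{equation}\label{4nls}
i\partial_tu=\Delta^2u-\beta\Delta u\pm|u|^\kappa u,\qquad\beta\ge0 .
\end{equation}
Here (H1)--(H3) hold with $m=2$, $\cH=H^2$, and $g\sim|x|^{4/3}$ at infinity. The identity
\[
(r^4+s^4)^2-8r^2s^2(r^2-s^2)^2=\big((r^2-s^2)^2-2r^2s^2\big)^2
\]
shows that $c_4^2=1/8$. Condition \eqref{astar} is linear in $\phi$, and $|\xi|^2$ satisfies it for every $\gamma$ when $a_1\ge2$. Therefore $a_*\le14/3$ for all $\beta\ge0$.

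\begin{corollary}
Let $u_0\in H^2\cap L^{\kappa+2}$ and $|x|^{2/3}u_0\in L^2$.\\
{\rm(i)} For the sign $+$, if $\kappa>2/n$ and $(n-4)\kappa<8$, the solution of \eqref{4nls} scatters in $H^2$. If $(n-4)\kappa\ge8$, there is a weak solution which scatters in $H^2$.\\
{\rm(ii)} For the sign $-$, if $\kappa>28/(3n)$ and $E(u_0)<0$, there is no global strong solution. If also $n\le7$ and $u_0\in H^4$, then $\|u(t)\|_\infty$ becomes unbounded in finite time.
\end{corollary}

When $\kappa$ is an even integer, $n\kappa/2$ is an integer. So (ii) covers every mass-supercritical polynomial nonlinearity, including the cubic one in all dimensions $n\ge5$.

2 (Beam dispersion). The symbol $\phi=\sqrt{1+|\xi|^4}-1$ satisfies (H1)--(H3) with $m=2$, and the constant is removed by a phase factor. Hence the solutions of $i\partial_tu=(1+\Delta^2)^{1/2}u+|u|^\kappa u$ with $u_0\in H^1$ and $|x|u_0\in L^2$ scatter in $H^1$ whenever $\kappa>2/n$ and $(n-2)\kappa<4$. The threshold is $2/n$ although the linear flow decays only like $t^{-n/4}$ in $L^\infty$ \cite{GPW}.

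3 (Fractional Schr\"odinger equation). For $\phi=|\xi|^m$, condition (H3) reads
\[
m>\tfrac14\big(3-n+\sqrt{n^2+2n+9}\big).
\]
It holds in every dimension if $m\ge1.37$.

\begin{corollary}
For such $m$, let $u_0\in H^{m/2}\cap L^{\kappa+2}$ and $|x|^{m'/2}u_0\in L^2$. No symmetry is assumed.\\
{\rm(i)} For the sign $+$ and $\kappa>2/n$, there is a global weak solution which scatters in $H^{m/2}$. It is unique if $n=1$, or if $m\ge2$ and $(n-m)\kappa<2m$.\\
{\rm(ii)} For the sign $-$, if $E(u_0)<0$ and $n\kappa/2>m+m^2c_m^2/(m-1)$, there is no global strong solution.
\end{corollary}

By \eqref{am}, the threshold in (ii) differs from the mass-critical power by $O((m-2)^2)$ as $m\to2$.

4 (Non-radial symbols). Theorems \ref{t1} and \ref{t3} apply to every finite sum $\phi(\xi)=\sum_j|B_j\xi|^{p_j}$, where the matrices $B_j$ are invertible and the exponents $p_j$ are as in Example 3. Theorem \ref{t2} applies when (H4) holds with $m_1=\max_jp_j$.

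\end{document}
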